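# Washington's theorem for modular forms in the cyclotomic $\mathbb Z_2$- and $\mathbb Z_3$-extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of weight at least 2, let $\ell\in\{2,3\}$, and let $p\ne\ell$ be prime. We prove that the $p$-adic valuation of a normalized critical value of $f$, twisted by characters of $\ell$-power conductor and fixed parity, is constant with finitely many exceptions. For $\ell\ge5$ we prove a version that allows a further twist by a character modulo $\ell$. The proof combines the Washington–Sinnott trace argument with a new theorem: for every large $n$, modular symbols of denominator $\ell^n$ generate the integral homology of a modular curve.

## 1. Introduction

Let $\ell\neq p$ be primes. Washington [Wa] proved that the $p$-part of the class number is bounded in the cyclotomic $\mathbb Z_\ell$-extension of an abelian field. He did so by showing that almost all of the relevant Dirichlet $L$-values are $p$-adic units. Lei and Vallières [LV] used Sinnott's form [Si] of the argument to show that the number of spanning trees in an abelian $\ell$-tower of graphs has $p$-adic valuation $\mu\ell^n+\nu$.

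The idea is as follows. First remove the largest possible power of $p$. If the remaining expression vanishes modulo $p$ at a root of unity of large $\ell$-power order, it vanishes at all Frobenius conjugates. Taking a trace leaves a relation with boundedly many terms, which one then rules out.

We apply this idea to an open problem on cusp forms: *are the critical values of a newform, twisted by characters of $\ell$-power conductor, nonzero modulo $p$ with finitely many exceptions?*

### Previous results

Anticyclotomic analogues are due to Vatsal [Vat] and Hida [Hi]. Ash and Stevens [AS] found infinitely many Dirichlet twists that are nonzero modulo $p$, without fixing a tower. Lee and Sun [LS] obtained quantitative results of that kind.

In a fixed cyclotomic tower, the best result I know is that of Kim and Sun [KS], who prove non-vanishing modulo $p$ for a *positive proportion* of characters. (My account of [KS] follows [LS] and [Kw].) Kwon [Kw] recently extended their method to imaginary quadratic fields. As set out in [Kw, §1], the method shows analytically that modular symbols of denominator $\ell^n$ span a subgroup of finite index in homology. It then propagates this subgroup along an arithmetic progression of exponents $n$. It therefore loses the other exponents, and the primes dividing the index.

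### New results

Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\overline{\mathbb Q}_p$, and let $v$ be the valuation with $v(p)=1$. Let $f=\sum a_ne^{2\pi inz}$ be a normalized newform of weight $k\ge2$ on $\Gamma_1(N)$. Fix $0\le j\le k-2$ and $\sigma=\pm1$. For a primitive Dirichlet character $\vartheta$ with $\vartheta(-1)=\sigma$, put
$$\mathcal L(\vartheta)=\frac{j!\,\tau(\vartheta)\,L(f,\bar\vartheta,j+1)}{(-2\pi i)^j\,\Omega}.$$
Here $\tau$ is the Gauss sum, and $\Omega$ is the cohomological period of sign $\sigma(-1)^j$, recalled in §5.

**Theorem 1.** There is a rational number $\mu\ge0$, depending only on $f,j,\sigma$ and $v$, with the following property. Let $\ell\ne p$ be prime, and let $\psi$ be a primitive character of conductor $D$ prime to $p\ell$. There is $n_0$ such that, for every $n\ge n_0$ and every $\chi$ of conductor $\ell^n$ with $\psi\chi(-1)=\sigma$:

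- **(a)** If $\ell\in\{2,3\}$, then $v(\mathcal L(\psi\chi))=\mu$.
- **(b)** If $\ell\ge5$, then $v(\mathcal L(\psi\chi))\ge\mu$, and some even character $\eta$ modulo $\ell$ satisfies $v(\mathcal L(\psi\chi\eta))\le\mu+v\big(\tfrac{\ell-1}2\big)$.

Moreover:

- **(c)** We have $\mu=0$ if $\bar\rho_f$ is absolutely irreducible and either $k=2$, or $p\nmid N$ and $p>k-2$.
- **(d)** If $k=2$, then $n_0$ depends on $p$ only through $\operatorname{ord}_\ell(p^{2(\ell-1)}-1)$.

This settles the problem for $\ell=2,3$. Parts (a) and (b) allow $p=2$, levels divisible by $p$ or $\ell$, and reducible $\bar\rho_f$. For $\ell\ge5$ the theorem covers every large exponent and every $p\neq\ell$, but I cannot remove the twist $\eta$.

The main new ingredient is the following.

**Theorem 2.** Let $\ell$ be any prime and $M\ge3$ a multiple of $\ell$. There is $n_0(\ell,M)$ such that, for every $n\ge n_0(\ell,M)$ and every integer $a_0$ prime to $\ell$, the cycles
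$$\{a/\ell^n,\ a'/\ell^n\},\qquad a\equiv a'\equiv a_0\pmod M,$$
generate $H_1(X(M),\mathbb Z)$.

**Corollary 3.** Let $E/\mathbb Q$ be an elliptic curve, $\ell\in\{2,3\}$ and $p\ne\ell$. Let $\mathbb Q_n$ be the $n$-th layer of the cyclotomic $\mathbb Z_\ell$-extension of $\mathbb Q$.

- **(a)** Let $\Pi_n$ be the product of the nonzero numbers $\tau(\chi)L(E,\bar\chi,1)/\Omega_E^+$, where $\chi$ runs over the characters of $\operatorname{Gal}(\mathbb Q_n/\mathbb Q)$. There are integers $\mu_p,\nu_p$ with $\operatorname{ord}_p\Pi_n=\mu_p\ell^n+\nu_p$ for all large $n$.
- **(b)** Suppose that $p\ge5$ is a prime of good reduction and that the $p$-adic Galois image contains $\mathrm{SL}_2(\mathbb Z_p)$. Let $F$ be an abelian field, unramified at $p$ and of degree prime to $p$. Then $\operatorname{Sel}_{p^\infty}(E/F\mathbb Q_n)$ and $\text{Ш}(E/F\mathbb Q_n)[p^\infty]$ are independent of $n$ for large $n$.

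Part (b) also uses a theorem of Bullach and Honnor [BH]. Theorem 2 applies when $p=\ell$ as well.

**Corollary 4.** Suppose $E/\mathbb Q$ has good supersingular reduction at 3. Then its 3-adic Mazur–Tate elements $\theta_n$ have $\mu$-invariant zero for all large $n$. If $a_3=0$, both signed 3-adic $L$-functions have $\mu$-invariant zero.

This is the case $p=3$ of the conjecture $\mu^+=\mu^-=0$ of Perrin-Riou [PR] and Pollack [Po].

The strategy of deducing non-vanishing from generation of homology is due to Kim and Sun. Our proof of generation is algebraic.

## 2. Period classes and Ihara's lemma

Write
$$u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad u'(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad\delta_t=\begin{pmatrix}t&0\\0&1\end{pmatrix}.$$
The letter $\lambda$ always denotes a prime. We use four known facts.

**(F1)** Primitive vectors in $\mathbb Z^2$ that are congruent modulo $M$ are $\Gamma(M)$-equivalent.

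**(F2)** (Fricke–Wohlfahrt [Wo].) If $M\mid M'$, then $\Gamma(M)$ is generated by its unipotent elements together with $\Gamma(M')$.

**(F3)** (Vaserstein [Vas]; see also [Li].) For $R=\mathbb Z[1/\lambda]$ and $m\ge1$, the group generated by $u(mR)$ and $u'(mR)$ contains a principal congruence subgroup of $\mathrm{SL}_2(R)$.

**(F4)** ([Se, II.1].) The group $K_\lambda=\mathrm{SL}_2(\mathbb Z_\lambda)$ is a maximal, self-normalizing subgroup of $\mathrm{SL}_2(\mathbb Q_\lambda)$. A dense subgroup acts on the Bruhat–Tits tree with an edge as fundamental domain. It is the amalgam of its intersections with $K_\lambda$ and $\delta_\lambda^{-1}K_\lambda\delta_\lambda$.

Let $A$ be an abelian group. Let $\mathcal H_M(A)$ be the group of homomorphisms $\Gamma(M)\to A$ that kill all unipotent elements. By (F2), restriction $\mathcal H_M(A)\to\mathcal H_{M'}(A)$ is injective. Put $\mathcal H(A)=\bigcup_M\mathcal H_M(A)$.

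The group $\mathrm{GL}_2(\mathbb Q)$ acts on $\mathcal H(A)$ by $(\xi|g)(\gamma)=\xi(g\gamma g^{-1})$, and $\Gamma(M)$ fixes $\mathcal H_M(A)$. By strong approximation, the action of $\mathrm{SL}_2(\mathbb Q)$ extends uniquely to an action of $\mathrm{SL}_2(\mathbb A_f)$ with open stabilizers. This action is compatible with conjugation by $\mathrm{GL}_2(\mathbb Q)$. The closure of $\Gamma(M)$ fixes $\mathcal H_M(A)$.

A *symbol of level $M$* is a $\Gamma(M)$-invariant function $\varphi:\mathbb P^1(\mathbb Q)^2\to A$ satisfying $\varphi(x,y)+\varphi(y,z)=\varphi(x,z)$. For $g\in\mathrm{GL}_2(\mathbb Q)$, the function $(\varphi|g)(x,y)=\varphi(gx,gy)$ is a symbol of some level. The *class* $[\varphi]\in\mathcal H_M(A)$ is the homomorphism $\gamma\mapsto\varphi(x,\gamma x)$. It does not depend on $x$, and $[\varphi|g]=[\varphi]|g$.

We need Ihara's lemma with arbitrary coefficients, so we include a proof. The amalgam argument is that of Ihara and Ribet [R2]. The use of Dirichlet's theorem is modelled on [BMS].

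**Lemma 2.1.** If $\lambda\nmid m$ and $\xi_1,\xi_2\in\mathcal H_m(A)$ satisfy $\xi_1=\xi_2|\delta_\lambda$ in $\mathcal H(A)$, then $\xi_1=0$.

*Proof.* The homomorphism $\xi_1-\xi_2|\delta_\lambda$ is defined on $\Gamma(m)\cap\Gamma_0(\lambda)$. It kills $u(m)$, and it kills $\Gamma(m\lambda)$ by (F2). Hence there is a homomorphism $\theta:(\mathbb Z/\lambda)^\times\to A$ such that
$$\xi_1(\gamma)-\xi_2(\delta_\lambda\gamma\delta_\lambda^{-1})=\theta(a),\tag{1}$$
where $a$ is the upper left entry of $\gamma$.

*Case 1: $\theta=0$.* Let $G$ be the principal congruence subgroup of level $m$ in $\mathrm{SL}_2(\mathbb Z[1/\lambda])$. By (F4), it is the amalgam of $\Gamma(m)$ and $\delta_\lambda^{-1}\Gamma(m)\delta_\lambda$ over $\Gamma(m)\cap\Gamma_0(\lambda)$. So $\xi_1$ and $\xi_2|\delta_\lambda$ glue to a homomorphism $G\to A$.

A unipotent element of $G$ fixes a vertex of the tree. It is thus conjugate into one of the two factors, and is killed. By (F3), $\xi_1$ kills a congruence subgroup. So $\xi_1=0$.

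*Case 2: $\xi_1=\xi_2$.* We show that $\theta=0$, and may assume $\lambda$ is odd. Write $[a,c]$ for the value of $\xi_1$ on any matrix in $\Gamma(m)$ with first column $(a,c)$. Left multiplication by unipotent matrices gives
$$[a,c]=[a+mtc,c]=[a,c+mta]\qquad(t\in\mathbb Z).$$
Equation (1) gives $[a,\lambda c]=[a,c]+\theta(a)$ when $\lambda\nmid a$.

By Dirichlet's theorem, every unit modulo $\lambda$ has a representative $a=-P$, with $P$ prime and $a\equiv1\pmod{2(\lambda-1)m^2}$. Then $[a,\pm m]=[1,\pm m]=0$. Put $o=(P-1)/2$. Since $\lambda^o\equiv\pm1\pmod P$,
$$0=[a,\lambda^om]=o\,\theta(a).$$
But $o\equiv-1\pmod{\lambda-1}$, so $\theta(a)=0$. Case 1 now applies.

*General case.* Choose a prime $\lambda'\nmid m\lambda$, and put $\xi_i'=\xi_i|\delta_{\lambda'}-\xi_i\in\mathcal H_{m\lambda'}(A)$. Then $\xi_1'=\xi_2'|\delta_\lambda$. Conjugation by $\delta_{\lambda'}$ preserves upper left entries, so the right side of (1) for this new pair is $\theta(a)-\theta(a)=0$. Case 1 gives $\xi_1=\xi_1|\delta_{\lambda'}$. Case 2, applied at $\lambda'$, gives $\xi_1=0$. ∎

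**Lemma 2.2.** If $\lambda$ acts invertibly on $A$, then $\mathrm{SL}_2(\mathbb Q_\lambda)$ fixes no nonzero element of $\mathcal H(A)$.

*Proof.* Let $\xi\in\mathcal H_{m\lambda^e}(A)$ be fixed, where $\lambda\nmid m$. It is fixed by $K_\lambda$ and by the closure of $\Gamma(m\lambda^e)$, hence by $\Gamma(m)$. By inflation–restriction, the obstruction to extending $\xi$ to $\Gamma(m)$ lies in $H^2(Q,A)$, where $Q=\mathrm{SL}_2(\mathbb Z/\lambda^e)$.

The group $Q$ is generated by elements of $\lambda$-power order. Its Sylow subgroups at other primes are cyclic or generalized quaternion, so they have trivial Schur multiplier. Thus $H_1(Q,\mathbb Z)$ and $H_2(Q,\mathbb Z)$ are $\lambda$-groups, and $H^2(Q,A)=0$.

So $\xi$ extends to $\Gamma(m)$. The extension kills every unipotent $\gamma$, because it kills $\gamma^{\lambda^e}$. Hence $\xi\in\mathcal H_m(A)$. The same argument gives $\xi|\delta_\lambda^{-1}\in\mathcal H_m(A)$. Lemma 2.1 gives $\xi=0$. ∎

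## 3. A vanishing criterion

The point of the next proposition is that the level may be divisible by any power of $\ell$.

**Proposition 3.1.** Let $\ell$ be prime, $R=\mathbb Z[1/\ell]$ and $m_0\ge1$. If a symbol $\varphi$ satisfies $\varphi(0,x)=0$ for all $x\in m_0R$, then $[\varphi]=0$.

*Proof.* Choose a level $M=m\ell^e$ of $\varphi$ that is divisible by $m_0$, with $\ell\nmid m$, $m>1$ and $e\ge1$. Put $\kappa=\varphi(\infty,0)$. Then $\varphi(\infty,x)=\kappa$ for all $x\in mR$.

Let $U$ be the group of integral powers of $\ell$ that are congruent to 1 modulo $mR$. Define a bipartite graph $\mathcal X_m$ as follows. Its *black* vertices are the unimodular vectors in $R^2$ congruent to $(1,0)$ modulo $mR$. Its *white* vertices are those congruent to $(0,1)$. A black vertex $x$ and a white vertex $y$ are adjacent if $\det(x,y)\in U$.

Every vertex $w$ has a neighbour $z$, and its neighbours are exactly the vectors
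$$\varepsilon(z+tw),\qquad\varepsilon\in U,\ t\in mR.$$

Consider the open cone
$$\Delta=\{(a,c)\in\mathbb Q_\ell^2:\ a\ne0,\ c/a\in\ell^e\mathbb Z_\ell\}.$$
The *type* of $(a,c)\in\Delta$ is the coset of $a$ modulo the open subgroup $U(1+\ell^e\mathbb Z_\ell)$ of $\mathbb Q_\ell^\times$. Each type is an open unbounded subset of $\mathbb Q_\ell$. It therefore contains $\ell$-adically arbitrarily large elements of $mR$. Let $\mathcal Y_m$ be the subgraph of $\mathcal X_m$ induced on the vertices in $\Delta$.

**Step 1.** *If $z$ and $z'=z+tw$ are neighbours of $w$, with $0\neq t\in mR$, then $z$ and $z'$ have common neighbours $\ell$-adically arbitrarily close to $z'/t$.*

Take $\varepsilon\in U$ with $\varepsilon\equiv1\pmod{mtR}$. The vector
$$\frac{z'-\varepsilon z}{t}=w+\frac{1-\varepsilon}{t}z=\varepsilon w+\frac{1-\varepsilon}{t}z'$$
is adjacent to both $z$ and $z'$. Since $R/mtR$ is finite, we can let $\varepsilon\to0$ in $\mathbb Q_\ell$.

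**Step 2.** *Two vertices of $\mathcal Y_m$ that are joined in $\mathcal X_m$ are joined in $\mathcal Y_m$.*

Suppose a path contains consecutive vertices $z_1,w,z_2$ with $w\notin\Delta$. The directions of the neighbours of $w$ are dense in $\mathbb P^1(\mathbb Q_\ell)$. So $w$ has a neighbour $z\in\Delta$ proportional to neither $z_1$ nor $z_2$.

By Step 1, $z_i$ and $z$ have a common neighbour $w_i\in\Delta$. Replace $w$ by $w_1,z,w_2$. This reduces the number of vertices of the path outside $\Delta$, and we repeat.

**Step 3.** Let $h$ be a $U$-invariant function on the vertices of one colour in $\mathcal Y_m$. Call $h$ *admissible* if there is a type $\alpha$ with the following property: for each vertex of the other colour and of type $\alpha$, the function $h$ is constant on its neighbours in $\mathcal Y_m$.

*Let $h$ be admissible. Suppose two paths in $\mathcal Y_m$ start at the same vertex, have the same sequence of types, and end in the domain of $h$. Then $h$ takes the same value at their endpoints.*

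First let $w\in\mathcal Y_m$ be any vertex of the other colour. Let $z,z'\in\mathcal Y_m$ be neighbours of $w$ of the same type $\beta$. We claim that $h(z)=h(z')$.

After scaling by $U$, write $z'=z+sw$. Choose $t\in mR$ in the coset $\beta\alpha^{-1}$, so large that $t+s$ lies in the same coset and
$$z''=z-tw=z'-(t+s)w$$
lies in $\Delta$. This is possible because $w$ lies in the open cone $\Delta$. Both $z/t$ and $z'/(t+s)$ lie in $\Delta$ and have type $\alpha$. By Step 1, each of the pairs $z'',z$ and $z'',z'$ has a common neighbour in $\Delta$ of type $\alpha$. Thus $h(z)=h(z'')=h(z')$, as claimed.

Every $w\in\mathcal Y_m$ has neighbours in $\Delta$ of every type: take $z+tw$ with $t$ large in a suitable coset. So we may define $h_\beta(w)=h(z)$, where $z$ is any neighbour of $w$ of type $\beta$.

The function $h_\beta$ is $U$-invariant. It is constant on the neighbours of each vertex of type $\beta$, so it is again admissible. We can therefore iterate the construction. For a path $w_0,\dots,w_r$ in which $w_i$ has type $\beta_i$, we get
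$$h(w_r)=h_{\beta_r}(w_{r-1})=\dots=\big(\cdots(h_{\beta_r})_{\beta_{r-1}}\cdots\big)_{\beta_1}(w_0).$$
The right side depends only on $w_0$ and the types.

**Step 4.** For $w=(a,c)$, write $\bar w=a/c\in\mathbb P^1(\mathbb Q)$. *If $x\in\mathcal Y_m$ is black of trivial type and $y$ is a neighbour of $x$, then*
$$\varphi(\infty,\bar y)=\varphi(\infty,\bar x)+\kappa.\tag{2}$$

After scaling by $U$, the vector $x$ is primitive in $\mathbb Z^2$ and congruent to $e_1=(1,0)$ modulo $M$. By (F1), $x=\gamma e_1$ for some $\gamma\in\Gamma(M)$. Then $\gamma^{-1}y$ is adjacent to $e_1$, so $\gamma^{-1}\bar y\in mR$. Hence $\varphi(\bar x,\bar y)=\varphi(\infty,\gamma^{-1}\bar y)=\kappa$, which proves (2).

In particular, the function $h(y)=\varphi(\infty,\bar y)$ on white vertices is admissible.

**Step 5.** Choose a prime $\lambda\equiv1\pmod M$. By (F3), the group generated by $u(m\lambda R)$ and $u'(m\lambda R)$ contains a congruence subgroup $\Gamma^*\subset\Gamma(M\lambda)$.

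Write $\gamma\in\Gamma^*$ as a word in these generators. The columns of the partial products give a path from $e_1$ to $\gamma e_1$ in $\mathcal X_{m\lambda}$. By Step 2, with $m\lambda$ in place of $m$, we can take this path inside $\Delta$. Extend it by one edge of $\mathcal X_{m\lambda}$ to a white vertex $y\in\Delta$. It is then also a path in $\mathcal Y_m$.

Apply to this path the map
$$(a,c)\mapsto(a,c/\lambda)\ \text{ on black vertices},\qquad(b,d)\mapsto(\lambda b,d)\ \text{ on white vertices}.$$
This map sends $\mathcal X_{m\lambda}$ into $\mathcal X_m$, preserves determinants, and fixes $e_1$. It preserves $\Delta$ and types, because $\lambda\in1+\ell^e\mathbb Z_\ell$. It multiplies every $\bar w$ by $\lambda$.

Step 3, applied to the path and its image, gives $\varphi(\infty,\bar y)=\varphi(\infty,\lambda\bar y)$. Both $\gamma e_1$ and its image have trivial type, so (2) gives
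$$\varphi(\infty,\gamma\infty)=\varphi(\infty,\lambda\cdot\gamma\infty)\qquad(\gamma\in\Gamma^*).$$
Thus $[\varphi]=[\varphi]|\delta_\lambda$. By Lemma 2.1, $[\varphi]=0$. ∎

## 4. Proof of Theorem 2

Let $\Lambda=H_1(X(M),\text{cusps};\mathbb Z)$ and $\varphi(x,y)=\{x,y\}\in\Lambda$. Since $M\geq3$, this is the universal symbol of level $M$. The group $\Lambda$ is finitely generated, and the values of $[\varphi]$ generate $H_1(X(M),\mathbb Z)$.

There are finitely many classes $a_0$ modulo $M$, so we may fix one. Choose a positive integer $r\equiv a_0\pmod M$ divisible by two distinct primes $\lambda_1,\lambda_2\nmid M$. We may likewise restrict $q=\ell^n$ to one residue class modulo $Mr$. Fix a power $q_0$ of $\ell$ in that class, and put
$$g=u'(q_0/r),\qquad\varphi'=\varphi-\varphi|g.$$
The symbol $\varphi'$ does not depend on $n$. With $s=q/r$ we have $u'(s)\in\Gamma(M)g$, so $\varphi|u'(s)=\varphi|g$.

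We use a matrix form of the folding lemma for continued fractions (compare [MF]):
$$u(x)u'(s)u(-x)u'(-s)=\begin{pmatrix}1+sx+s^2x^2&-sx^2\\s^2x&1-sx\end{pmatrix}.$$
Suppose $x\in Mr^2\ell^{-h}\mathbb Z$, with $0\le 2h\le n$. Then $sx$, $sx^2$ and $s^2x$ lie in $M\mathbb Z$, so this matrix lies in $\Gamma(M)$.

The matrix $u(x)u'(s)u(-x)$ therefore lies in $\Gamma(M)g$. It fixes $x$ and sends $\infty$ to $x+r/q$. Hence $\varphi(x,x+r/q)=(\varphi|g)(x,\infty)$, that is, $\varphi(\infty,x+r/q)=\varphi'(\infty,x)$. Subtracting the case $x=0$ gives
$$\Big\{\frac rq,\ \frac{r+qx}q\Big\}=\varphi'(0,x).\tag{3}$$
Both numerators on the left are integers congruent to $a_0$ modulo $M$.

Let $\Lambda'\subset\Lambda$ be generated by all $\varphi'(0,x)$ with $x\in Mr^2\mathbb Z[1/\ell]$. Finitely many such $x$ suffice. By (3), for all large $n$ in our class, $\Lambda'$ lies in the span of the cycles in Theorem 2. It remains to show that $H_1(X(M),\mathbb Z)\subset\Lambda'$.

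Put $A=\Lambda/\Lambda'$, and let $\xi\in\mathcal H_M(A)$ be the class of $\varphi$ modulo $\Lambda'$. Proposition 3.1, applied to $\varphi'$ modulo $\Lambda'$, gives $\xi|g=\xi$.

For $\lambda\in\{\lambda_1,\lambda_2\}$, the class $\xi$ is fixed by $K_\lambda$, and hence also by $g^{-1}K_\lambda g$. Since $g\notin K_\lambda$, these two groups generate $\mathrm{SL}_2(\mathbb Q_\lambda)$ by (F4). By Lemma 2.2, the image of $\xi$ in $\mathcal H_M(A[1/\lambda])$ is zero.

Every value of $\xi$ is therefore killed by a power of $\lambda_1$ and by a power of $\lambda_2$. Thus $\xi=0$, as required. ∎

We will use the theorem in the following form.

**($*$)** *Let $n\ge n_0(\ell,M)$ and $\ell\nmid a_0$. If a symbol $\varphi$ of level $M$, with values in any abelian group, satisfies $\varphi(\infty,a/\ell^n)=0$ for all $a\equiv a_0\pmod M$, then $[\varphi]=0$.*

## 5. Proof of Theorem 1

### 5.1. Periods

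For a polynomial $P$ of degree at most $k-2$, put $I(x,y;P)=2\pi i\int_x^yf(z)P(z)\,dz$ and
$$\Phi(x,y;P)=\Omega^{-1}\big(I(x,y;P)+\sigma(-1)^jI(-x,-y;P(-z))\big).$$
By the Eichler–Shimura isomorphism, $\Phi\ne0$. By [Sh], we can choose $\Omega$ so that the values for $P\in\mathbb Z[z]$ lie in the Hecke field of $f$ and have bounded denominators. Scale $\Omega$ by an element of that field so that their minimal valuation is 0. This is the cohomological period of [PW, §2].

For $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_1(N)$ we have
$$\Phi(\gamma x,\gamma y;P)=\Phi\big(x,y;(cz+d)^{k-2}P(\gamma z)\big).\tag{4}$$
Let $\epsilon$ be the nebentypus of $f$, with $\epsilon(\lambda)=0$ for $\lambda\mid N$. The Hecke relation is
$$a_\lambda\Phi(x,y;P)=\sum_{b\bmod\lambda}\Phi\Big(\frac{x+b}\lambda,\frac{y+b}\lambda;P(\lambda z-b)\Big)+\epsilon(\lambda)\Phi\big(\lambda x,\lambda y;\lambda^{k-2}P(z/\lambda)\big).\tag{5}$$
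For $\vartheta$ of conductor $m>2$ and parity $\sigma$, Birch's formula reads
$$\mathcal L(\vartheta)=\sum_{a\in(\mathbb Z/m)^\times/\pm1}\vartheta(a)\,\Phi\big(\infty,\tfrac am;(z-\tfrac am)^j\big).\tag{6}$$
It follows by integrating $\sum_a\vartheta(a)f(z+a/m)=\tau(\vartheta)\sum_n\bar\vartheta(n)a_ne^{2\pi inz}$ against $z^j$ and pairing $a$ with $-a$.

Put $\varphi_P=\Phi(\cdot,\cdot;P)$, extended linearly to $P\in\overline{\mathbb Z}_p[z]$. Put $\varphi=\varphi_{z^j}$, so that $\varphi(-x,-y)=\sigma\varphi(x,y)$. By (4), $\varphi_P$ modulo $p^s$ is a symbol invariant under $\Gamma_1(N)\cap\Gamma(p^s)$. Define
$$\mu=\sup_M\ \min_{\gamma\in\Gamma(M)}v\big(\varphi(\infty,\gamma\infty)\big).$$
For $k=2$, (F2) shows that $\mu$ is simply the minimal valuation of a period of $\varphi$ on $\Gamma_1(N)$.

**Lemma 5.1.** The number $\mu$ is finite. It is zero under the hypotheses of Theorem 1(c).

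*Proof.* Suppose $\varphi_P$ has class zero modulo an ideal containing $p^s$. Let $\lambda\equiv1\pmod{Np^s}$, and choose the $b$ in (5) divisible by $Np^s$. All the polynomials in (5) are then congruent to $P$.

The $\lambda+1$ integer matrices in (5) have determinant $\lambda$ and are congruent to 1 modulo $Np^s$. By (F1), each sends every cusp to a $\Gamma(Np^s)$-equivalent cusp. So each fixes $\varphi_P$ modulo the ideal. Since $\lambda+1\equiv2$, we obtain
$$(a_\lambda-2)\varphi_P\equiv0.\tag{7}$$

We have $\varphi\ne0$. Indeed, by (4) the polynomials $P$ with $\varphi_P=0$ form a proper $\Gamma_1(N)$-stable subspace of the irreducible representation $\mathrm{Sym}^{k-2}$.

Suppose $\mu=\infty$. Then (7) holds for $\varphi$ modulo every $p^s$. By Chebotarev's theorem, $\rho_f$ has trace 2 and determinant 1 on $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\zeta_{Np^\infty}))$. But $\rho_f$ is absolutely irreducible [R1], so its restriction to this normal subgroup is semisimple, and hence trivial. Then $\rho_f$ has abelian image, a contradiction.

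Now assume the hypotheses of (c), and suppose $\mu>0$. The polynomials $P$ over $\overline{\mathbb F}_p$ with $[\varphi_P]=0$ form a $\Gamma_1(N)$-stable subspace containing $z^j$. Under (c), $\mathrm{Sym}^{k-2}(\overline{\mathbb F}_p^2)$ is an irreducible $\Gamma_1(N)$-module, so this subspace is everything.

Some $\varphi_P$ is nonzero over $\overline{\mathbb F}_p$. Thus (7) gives $a_\lambda\equiv2$ for all $\lambda\equiv1\pmod{Np}$. The preceding argument, applied to $\bar\rho_f$, gives a contradiction. ∎

Let $\mathfrak b=\{v\ge\mu\}$ and $\mathfrak a=\{v>\mu\}$, as ideals of $\overline{\mathbb Z}_p$.

If $k>2$, fix $B=p^s$ with $s>\mu+v(\ell-1)$, and write $\doteq$ for congruence modulo $B$. If $k=2$, put $B=1$ and let $\doteq$ mean equality. In both cases, $\varphi$ is invariant under $\Gamma_1(N)\cap\Gamma(B)$ up to $\doteq$.

The supremum defining $\mu$ is attained, because the valuations lie in a discrete set. Hence
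$$[\varphi\bmod\mathfrak b]=0,\qquad\xi:=[\varphi\bmod\mathfrak a]\ne0.\tag{8}$$

### 5.2. Primitive Fourier components

Let $L$ be a positive integer prime to $p$. The cyclic group $Z_L=BL^{-1}\mathbb Z/B\mathbb Z$ acts through $u$ on the $\overline{\mathbb Z}_p$-span of the classes $\xi|u(Bt/L)$, $t\in\mathbb Z$. This span is a direct sum of eigenspaces for the characters of $Z_L$.

**Lemma 5.2.** The class $\xi$ has a nonzero component at some faithful character of $Z_L$.

*Proof.* The class $\xi$ is fixed by $u(B\widehat{\mathbb Z})$. For $\lambda\mid L$, let $e_\lambda$ be the operator that averages over $u(\lambda^{-1}\mathbb Z_\lambda)/u(\mathbb Z_\lambda)$. On our span, this is averaging over the subgroup of order $\lambda$ in $Z_L$. We must show that $\xi\big|\prod_{\lambda\mid L}(1-e_\lambda)\ne0$.

Apply the factors one at a time. If the claim fails, then at some stage we have a class $\xi'\neq0$ and a new prime $\lambda\mid L$ with $\xi'|e_\lambda=\xi'$. Here $\xi'$ is obtained from $\xi$ by operators at primes other than $\lambda$. We show that $\mathrm{SL}_2(\mathbb Q_\lambda)$ fixes $\xi'$, contradicting Lemma 2.2.

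If $\lambda\nmid N$, then $\xi'$ is fixed by $K_\lambda$ and by $u(\lambda^{-1}\mathbb Z_\lambda)$. These generate $\mathrm{SL}_2(\mathbb Q_\lambda)$ by (F4).

If $\lambda\mid N$, use (5) with all $b$ divisible by $B$. It gives
$$a_\lambda\xi=\lambda^{j+1}\,\xi|e_\lambda|\delta_\lambda^{-1}.$$
The operators $e_{\lambda'}$ with $\lambda'\ne\lambda$ commute with $e_\lambda$ and $\delta_\lambda$, so $\xi'$ satisfies the same relation. Hence $\xi'|\delta_\lambda^{-1}=\lambda^{-j-1}a_\lambda\xi'$.

The scalar is a unit, since non-units are nilpotent in $\overline{\mathbb Z}_p/\mathfrak a$ and $\xi'\ne0$. So the stabilizer of $\xi'$ in $\mathrm{SL}_2(\mathbb Q_\lambda)$ is open and normalized by $\delta_\lambda$. It therefore contains $u(\mathbb Q_\lambda)$ and $u'(\mathbb Q_\lambda)$, which generate the whole group. ∎

### 5.3. The trace argument

Let $q=\ell^n$ with $n$ large. From now on, choose the integers $a,b,t$ that represent residue classes to be divisible by $B$. Put
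$$\varphi_\psi=\sum_{b\in(\mathbb Z/D)^\times}\psi(b)\,\varphi|u(b/D),\qquad F(a)=\varphi_\psi(\infty,a/q).$$
Up to $\doteq$, the value $F(a)$ depends only on $a$ modulo $q$, and $F(-a)\doteq\chi(-1)F(a)$.

Let $\ell^*=\ell$ if $\ell$ is odd, and $\ell^*=4$ if $\ell=2$. Let $W\subset(\mathbb Z/q)^\times$ be the cyclic $\ell$-group of classes congruent to 1 modulo $\ell^*$. For a coset $C$ of $W$, put
$$S_C=\sum_{a\in C}\chi(a)F(a).$$
Then $S_{-C}\doteq S_C$.

In (6), write the cusps as $x=a/q+b/D$. Since $(z-x)^j\doteq z^j$, we get
$$\mathcal L(\psi\chi)\doteq\chi(D)\psi(q)\sum_{C\bmod\pm1}S_C.\tag{9}$$

**Claim 1.** *For large $n$, every $S_C$ lies in $\mathfrak b$.*

Let $m\ell^e$ be a level of $\varphi_\psi$ modulo $\mathfrak b$, with $\ell\nmid m$, $B\mid m$ and $e\ge2$. Take $n>e$. By (8), this symbol has class zero. Choose the representatives $a$ divisible by $m$. Then (F1) shows that $F(a)$ modulo $\mathfrak b$ depends only on $a$ modulo $\ell^e$. Since $\chi$ is nontrivial on the classes congruent to 1 modulo $\ell^e$, the claim follows.

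**Claim 2.** *For large $n$, some $S_C$ does not lie in $\mathfrak a$.*

Let $K/\mathbb Q_p$ be generated by the coefficients of $f$, the values of $\psi$, and the $\ell^*$-th roots of unity. Let $\ell^c$ be the number of $\ell$-power roots of unity in $K$, and assume $n\ge2c$.

The group $\operatorname{Gal}(K(\zeta_q)/K)$ is generated by Frobenius. It is the subgroup of $(\mathbb Z/q)^\times$ of classes congruent to 1 modulo $\ell^c$. Thus its order is prime to $p$, and every $q$-th root of unity outside $K$ has trace zero.

The character $\chi$ is primitive, hence faithful on $W$. So the elements $w\in W$ with $\chi(w)\in K$ are exactly those of the form $1+tq/\ell^c$. On them, $\chi(1+tq/\ell^c)=\zeta^t$, where $\zeta$ is a primitive $\ell^c$-th root of unity.

Suppose that every $S_C$ lies in $\mathfrak a$. For $a$ prime to $\ell$, take the trace to $K$ of
$$\chi(a)^{-1}S_{aW}=\sum_{w\in W}\chi(w)F(aw).$$
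The values of $F$ lie in $K$, and the trace preserves $\mathfrak a$. Dividing by the degree gives
$$\sum_{t\bmod\ell^c}\zeta^t\,F(a+atq/\ell^c)\equiv0\pmod{\mathfrak a}.\tag{10}$$

For each primitive $\ell^c$-th root of unity $\omega$, define
$$\varphi_\omega=\sum_{t\bmod\ell^c}\omega^t\,\varphi_\psi|u(t/\ell^c)\pmod{\mathfrak a}.$$
These finitely many symbols do not depend on $n$ or $\chi$. Let $M\geq3$ be a common level for them, divisible by $B\ell^c$.

Given $\omega$, choose $a_0$ divisible by $B$ with $\omega^{a_0}=\zeta$. Equation (10) says that $\varphi_\omega(\infty,a/q)=0$ for all $a\equiv a_0\pmod M$. If $n\ge n_0(\ell,M)$, then ($*$) gives $[\varphi_\omega]=0$. This holds for every $\omega$.

On the other hand, by Lemma 5.2 there is a faithful character $\nu$ of $Z_{D\ell^c}$ at which $\xi$ has a nonzero component $\xi_\nu$. Choose $\omega$ with $\nu(t/\ell^c)=\omega^{-t}$ for $t\in B\mathbb Z$. The $\nu$-component of $[\varphi_\omega]$ is then
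$$\ell^c\Big(\sum_{b\in(\mathbb Z/D)^\times}\psi(b)\nu(b/D)\Big)\xi_\nu.$$
The sum is a primitive Gauss sum. It divides $D$, so it is a $p$-adic unit. Hence $[\varphi_\omega]\ne0$. This contradiction proves Claim 2.

**Conclusion.** For large $n$, the two claims give $\min_Cv(S_C)=\mu$.

If $\ell\in\{2,3\}$, then $(\mathbb Z/q)^\times=\pm W$. The sum in (9) has a single term, which proves (a).

If $\ell\ge5$, then (9) gives $v(\mathcal L(\psi\chi))\ge\mu$. Replacing $\chi$ by $\chi\eta$ multiplies $S_C$ by $\eta(C)$. By Fourier inversion on $(\mathbb Z/\ell)^\times/\pm1$, each $\frac{\ell-1}2S_C$ is, up to $\doteq$, a $\overline{\mathbb Z}_p$-linear combination of the values $\mathcal L(\psi\chi\eta)$ with $\eta$ even. Taking $C$ with $v(S_C)=\mu$ proves (b).

Part (c) is Lemma 5.1.

If $k=2$, then $B=1$, and all the levels and thresholds above depend only on $N,D,\ell$ and $c$. The residue degree $d$ of $K$ is bounded in terms of $f,\psi$ and $\ell$. Since $\ell^c\mid p^d-1$, we have $c\le\operatorname{ord}_\ell(p^{2(\ell-1)}-1)+\operatorname{ord}_\ell d$. This proves (d). ∎

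## 6. Elliptic curves

Let $f$ be the newform of $E$. The Néron period $\Omega_E^\sigma$ is a rational multiple of $\Omega$.

Suppose $p$ is an odd prime of good reduction and $E[p]$ is irreducible. Then the ratio of these periods is a $p$-adic unit (see [GV, §3]), so we may take $\Omega=\Omega_E^\sigma$. Moreover, $E[p]$ is odd, hence absolutely irreducible, and so $\mu=0$.

*Proof of Corollary 3.* (a) The factors of $\Pi_n$ are permuted by Galois conjugation, so $\Pi_n\in\mathbb Q^\times$. By Theorem 1(a), there is an integer $\mu_p$ such that, for large $n$, each of the $\ell^n-\ell^{n-1}$ new factors at layer $n$ has valuation $\mu_p$. Summing over the layers gives the formula.

(b) We use the following case of the first main theorem of [BH, §1.1], which rests on Kato's Euler system. Let $p$ be as in (b), and let $K$ be an abelian field unramified at $p$, with Galois group $G$. Then the image of the Mazur–Tate element $\theta_K$ under $g\mapsto g^{-1}$ lies in
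$$\operatorname{Fitt}^0_{\mathbb Z_p[G]}\big(\operatorname{Sel}_{p^\infty}(E/K)^\vee\big).$$

Put $F_n=F\mathbb Q_n$. Since $p\nmid[F_n:\mathbb Q]$, the module $X_n=\operatorname{Sel}_{p^\infty}(E/F_n)^\vee\otimes\overline{\mathbb Z}_p$ is the direct sum of its character components. For the same reason, the Selmer group over any subfield of $F_n$ is the corresponding group of Galois invariants.

Let $\vartheta$ be a character of $\operatorname{Gal}(F_n/\mathbb Q)$, and let $K$ be the field it cuts out. The conductors of $K$ and $\vartheta$ agree, so Birch's formula gives $\bar\vartheta(\theta_K)=\mathcal L(\bar\vartheta)$. If this is a unit, the $\vartheta$-component of $X_n$ is zero.

The characters of all the fields $F_n$ have the form $\psi\chi$. Here $\chi$ has $\ell$-power conductor, and $\psi$ ranges over a finite set of characters of conductor prime to $p\ell$. By Theorem 1(a) and (c), all but finitely many of the values $\mathcal L(\psi\chi)$ are units.

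Choose $n_1$ so that all the exceptional characters factor through $\operatorname{Gal}(F_{n_1}/\mathbb Q)$. For $n\ge n_1$, the group $\operatorname{Gal}(F_n/F_{n_1})$ acts trivially on $\operatorname{Sel}_{p^\infty}(E/F_n)$, and hence on its quotient $\text{Ш}(E/F_n)[p^\infty]$. Its order is prime to $p$, so restriction from $F_{n_1}$ is an isomorphism for both groups. ∎

*Proof of Corollary 4.* Take $p=\ell=3$. Supersingularity implies that $E[3]$ is irreducible. By Lemma 5.1, the even symbol $\varphi$ has nonzero class modulo 3.

Up to a unit, the coefficients of $\theta_n\in\mathbb Z_3[\operatorname{Gal}(\mathbb Q_n/\mathbb Q)]$ are the numbers $\varphi(\infty,a/3^{n+1})$ with $a\equiv1\pmod3$. By ($*$), one of them is a unit for every large $n$.

If $a_3=0$, then by [Po, Proposition 6.18], $\theta_n$ is a multiple of the image of $L_3^+$ or of $L_3^-$, according to the parity of $n$. Since both parities occur, neither function is divisible by 3. ∎
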